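# Quantum diffusion for the Anderson model at fixed disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove quantum diffusion for the Anderson model on $\mathbb Z^d$, $d\ge3$, with a weak Gaussian potential, in infinite volume and as time tends to infinity at fixed disorder. At bulk energies the Kubo conductivity exists and is positive and finite, and the averaged two-point function has a diffusion pole. The averaged mean square displacement grows linearly in time, and the position satisfies a central limit theorem.

## 1 Introduction

The random Schrödinger operator
$$H=-\Delta+\lambda V\quad\text{on }\ell^2(\mathbb Z^d)\tag{1.1}$$
is expected to describe a metal when $d\ge3$ and $\lambda$ is small. Let $G=(H-E-i\varepsilon)^{-1}$ and let $\rho$ be the density of states. Disertori, Pinson and Spencer [DPS] recorded this conjecture, both for (1.1) and for band matrices, as a diffusion pole. In our normalization it reads
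$$\sum_x e^{ip\cdot x}\,\mathbb E|G_{0x}|^2\simeq\frac{\pi\rho(E)}{\varepsilon+Dp^2}.\tag{1.2}$$
They controlled the oscillating average $\mathbb E\,G_{0x}G_{x0}$ for band matrices and left (1.2) open. Its time-dependent form, linear growth of the mean square displacement, is Problem 3 on Simon's list [Si].

Erdős, Salmhofer and Yau [ESY] derived the heat equation at times $\lambda^{-2-\kappa}$ as $\lambda\to0$. Black, Drogin and Hernández [BDH] obtained diffusion for larger $\kappa$ by resolvent methods. For band and block matrices see [YY, DYYY, LY, Fu]. In these works the time or the volume is bounded in terms of the coupling or the band width. At fixed $\lambda$, the preprint [OA] obtains an interval of absolutely continuous spectrum for uniformly distributed potentials, and states that the diffusion problem is not resolved there.

Our main result is (1.2) for Gaussian $V$ and fixed small $\lambda$, in the diffusive limit $\varepsilon\downarrow0$, $p=O(\sqrt\varepsilon)$. It implies diffusion as $t\to\infty$ for states with energy in the bulk. All statements are averaged over the disorder. Band matrices are not treated.

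We reveal the potential gradually and replace its hidden part by a self-consistent damping, as in the flows of [SW, YY]. The Ward identity turns the damped sites into an electrical network, like the voltage probes of [Bü]. Revealing randomness then amounts, up to a small martingale, to adding resistors in series. The martingale estimate is modelled on [KS]. Rare bad regions are removed by an induction on scales, in the tradition of [FS, BK].

The closest work is [OA], which already contains much of this architecture. It controls the entrywise square of $G$, the fourth powers of its rows (as in [BDH]) and the inverse of the network Laplacian. It also removes a bad region after spreading out the waves that the region emits. We prove the versions we need and use no result of [OA].

There the network is compared with a Laplacian up to constant factors, whereas diffusion requires exact asymptotics. Three further ingredients give these:

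- A homogenization step squares the relative error at each scale and so selects one conductivity.
- The flow carries boundary values, and the conserved energy yields the left side of (1.2).
- A no-trapping estimate identifies the time constant with $\rho$.

**Notation.** Constants $C,c$, and those implicit in $\lesssim$ and $O(\cdot)$, depend only on $d$ and the energy interval. In Sec. 6 they may also depend on $\lambda$. We write $Q(x,r)$ for the cube of centre $x$ and radius $r$, $e_x$ for the coordinate vectors, and $\mathcal G=(-\Delta)^{-1}$ on $\mathbb Z^d$. The symbol of $-\Delta$ is $\omega(k)=\sum_j2(1-\cos k_j)$.

## 2 Model

Let $d\ge3$ and let the $V_x$ be independent standard Gaussians. Fix a compact interval $\mathcal I\subset(0,4d)$ disjoint from $4\mathbb Z\cup\{2d\}$. Put
$$\bar T(x)=\mathbb E|G_{0x}|^2,\qquad\rho_\varepsilon(E)=\frac1\pi\mathbb E\operatorname{Im}G_{00}=\frac\varepsilon\pi\sum_x\bar T(x).$$
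Then $\rho_\varepsilon(E)\to\rho(E)$ for almost every $E$.

**Theorem 1.** *There is $\lambda_0>0$ such that for each fixed $0<\lambda\le\lambda_0$ there is a continuous function $\sigma:\mathcal I\to[c\lambda^{-2},C\lambda^{-2}]$ with the following properties. As $\varepsilon\downarrow0$, uniformly in $E\in\mathcal I$, we have $c\le\rho_\varepsilon\le C/\lambda$ and*
$$\varepsilon^2\sum_xx_1^2\,\bar T(x)\longrightarrow2\sigma(E).\tag{2.1}$$
*Moreover, uniformly for $p/\sqrt\varepsilon$ in bounded sets,*
$$\sum_xe^{ip\cdot x}\,\bar T(x)=(1+o(1))\frac{\pi\rho_\varepsilon(E)}{\varepsilon+D_\varepsilon p^2},\qquad D_\varepsilon=\frac{\sigma(E)}{\pi\rho_\varepsilon(E)}.\tag{2.2}$$

**Theorem 2.** *Fix $0<\lambda\le\lambda_0$ and put $D=\sigma/(\pi\rho)$. Let $F$ be real, smooth and supported in the interior of $\mathcal I$, and let $\Psi_t=e^{-itH}F(H)e_0$. Then, for every $q\in\mathbb R^d$,*
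$$\lim_{t\to\infty}\sum_xe^{iq\cdot x/\sqrt t}\,\mathbb E|\Psi_t(x)|^2=\int F(E)^2e^{-2D(E)q^2}\rho(E)\,dE,\tag{2.3}$$
$$\lim_{t\to\infty}\frac1t\sum_x|x|^2\,\mathbb E|\Psi_t(x)|^2=4d\int F(E)^2D(E)\rho(E)\,dE.\tag{2.4}$$

Besides the Combes–Thomas bound and standard oscillatory integral estimates, we use three known results.

- Wegner's estimate [We]: for a cube $Q$, $\mathbb P(\operatorname{dist}(E,\operatorname{spec}H_Q)\le t)\lesssim\lambda^{-1}|Q|t$. The average of $\operatorname{Im}G_{00}$ over $V_0$ alone is at most $C/\lambda$.
- The fractional moment bound $\mathbb E|G_{xy}|^{1/2}\lesssim\lambda^{-1/2}$ [AM].
- [AENSS, Lemma 3.1]: if the matrix $\Sigma$ has semidefinite imaginary part, then
$$\big|\{\tau\in\mathbb R:\|X(\Sigma-\tau)^{-1}X\|_{HS}>t\}\big|\le C\|X\|_{HS}^2/t.\tag{2.5}$$

**Outline of the paper.** Sec. 3 introduces the network. Sec. 4 proves two finite volume estimates, one for lowering the damping and one for removing a defect. Sec. 5 iterates them over all scales. Sec. 6 proves Theorems 1 and 2. The deterministic starting point is in Appendix A.

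## 3 Network approach

Let $m$ solve $m=G^0_{00}$, where $G^0=(-\Delta-E-\lambda^2m)^{-1}$. By Appendix A, $|m|\asymp\operatorname{Im}m\asymp1$. Let $\mathcal D$ be the disc of radius $\frac12\operatorname{Im}m$ about $m$.

**Systems.** A *system* in a cube $\Lambda$ has Green's function
$$G=(-\Delta_\Lambda+U-E-i\varepsilon-v)^{-1},\qquad U\text{ real},\quad\operatorname{Im}v\ge0.$$
On a set $A$ of *open* sites, $v_x=\eta_xg_x$ with $g_x\in\mathcal D$. Here $\eta_x$ is the variance of the part of the potential that is still hidden. Other sites with $v_x\ne0$ are *frozen*. To *close* a site is to add its hidden potential to $U_x$ and set $v_x=0$. The system is *tuned* if $g_x=G_{xx}$ on $A$.

There is always a small parameter $\eta$, with $\ell=\log(1/\eta)$, such that $e^{-2\ell^2}\le\eta_x\le\eta$ and $|\Lambda|,\varepsilon^{-1}\le\eta^{-C}$. We write $X\prec Y$, or $X=O_\prec(Y)$, for $|X|\le\ell^CY$. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability at most $e^{-c\ell^2}$.

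**Leads.** We divide the damping among *leads* $i$ of strength $\Gamma_i$:

- each open site carries a *probe* of strength $\operatorname{Im}v_x$;
- each frozen site carries a *sink* of strength $\operatorname{Im}v_x$;
- every site carries in addition an *$\varepsilon$-sink* of strength $\varepsilon$.

As an index of $G$, a lead stands for its site. Put
$$T_{xy}=|G_{xy}|^2,\quad a_x=\operatorname{Im}G_{xx},\quad\psi_x=(\Gamma_i^{1/2}G_{ix})_i,\quad\mathbb G_{ij}=\Gamma_i^{1/2}G_{ij}\Gamma_j^{1/2},\quad\|u\|_\Gamma^2=\sum_i\Gamma_i|u_i|^2.$$
The matrix $G$ is symmetric. The Ward identity $\operatorname{Im}G=\bar G(\varepsilon+\operatorname{Im}v)G$ shows that
$$\|Gh\|_\Gamma^2=\langle h,\operatorname{Im}G\,h\rangle,\quad\|\psi_x\|^2=a_x,\quad S=1+2i\mathbb G\text{ is unitary},\quad\bar S\psi_x=\bar\psi_x.\tag{3.1}$$
In particular $\|\mathbb G\|\le1$. For $x,y\in A$ we follow the quantities
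$$I_x=\sum_{y\in A}\eta_yT_{xy}^2,\quad I=\max_xI_x,\quad M_{xy}=\sqrt{\eta_x\eta_y}\,G_{xy}^2,\quad k_x=\varepsilon\sum_{y\in\Lambda}T_{xy},\quad K=\sum_{x\in A}\Gamma_xk_x.$$

**The Dirichlet form.** Let $c_{ij}=|\mathbb G_{ij}|^2$ and $w_i=\sum_jc_{ij}=\Gamma_ia_i$. For a real function $f$ on the leads put
$$\mathcal E(f)=\tfrac12\sum_{i,j}c_{ij}(f_i-f_j)^2=\tfrac12\|[f,\mathbb G]\|_{HS}^2.$$
Functions on $A$ are extended by zero to the sinks unless we say otherwise. On them $\mathcal E$ has the positive definite matrix $w-c$, whose inverse we call $\Theta$.

Adding resistances $\zeta_x\in[0,\infty]$ in series with the probes gives the form
$$\mathcal E^{[\zeta]}(f)=\min_h\Big\{\mathcal E(h)+\sum_{x\in A}(f_x-h_x)^2/\zeta_x\Big\},$$
where $h=f$ on the sinks. Its inverse is $\Theta+\zeta$, and successive resistances add.

Let $\bar\eta=\max\eta_x$. Splitting Fourier space at $|p|=\bar\eta^{1/4}$ and using $d\ge3$ gives, for $h$ on $A$,
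$$\langle h,\mathcal Gh\rangle\lesssim\bar\eta^{1/2}\sum_xh_x^2/\eta_x+\bar\eta^{1/4}\|h\|_1^2.\tag{3.2}$$
By duality, if $w_x\asymp\eta_x$ and $\Theta\lesssim w^{-1}+\mathcal G$, then for all $b_x\ge0$
$$\sum_x\eta_xb_xf_x^2\lesssim\Big(\max b+\bar\eta^{1/4}\sum_x\eta_xb_x\Big)\mathcal E(f).\tag{3.3}$$

**Lemma 1.** *Suppose $G_{xx}\in\mathcal D$ on $A$, and change each $g_x$ by at most $\theta\le c$. For $x,y\in A$, the quantities $G_{xy}$, $\psi_x$, $k_x$, $I^{1/4}$ and $M$ change by $O(\theta)$ in norm. The number $K$, and $\mathcal E(f)$ for every $f$ on the leads, change by a factor $1+O(\theta)$.*

**Proof.** Keep the old strengths at first, and let $B=(v'-v)/\Gamma$ on the probes. Then
$$\psi'_x=(1-\mathbb GB)^{-1}\psi_x,\qquad G'_{xy}-G_{xy}=\psi_x^TB\psi_y',\qquad\mathbb G'=\mathbb G+\mathbb G'B\mathbb G,$$
$$[f,\mathbb G']=(1-\mathbb GB)^{-1}[f,\mathbb G](1-B\mathbb G)^{-1}.$$
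For $M$ use Schur's test. For $I$ interpolate between the bounds on $G_{xy}$ and $\psi_x$. The strengths themselves change by factors $1+O(\theta)$. ∎

**Lemma 2.** *The map $\Phi(g)=(G_{xx})_{x\in A}$ does not increase the maximum over $x$ of the hyperbolic distances in the upper half-plane. If $G_{xx}\in\mathcal D$ and $\|M\|\le\frac14$, then $\Phi$ contracts the norm of $\ell^2(A,\eta_x)$ by $\frac12$ on a uniform neighbourhood of $g$. If also $|\Phi(g)-g|\le\theta\le\ell^{-4}$, there is a tuned $g'$ with $|g'-g|\prec\theta$.*

**Proof.** We have $\partial\Phi_x/\partial g_y=\eta_yG_{xy}^2$ and $\sum_y\eta_yT_{xy}\operatorname{Im}g_y\le\operatorname{Im}\Phi_x$. This is the first claim. The Jacobian is conjugate to $M$, so Lemma 1 gives the second. For the third, iterate $\Phi$. Each of the first $\ell^3$ iterations moves $g$ by $O(\theta)$, and the contraction controls the rest. ∎

**Lemma 3.** *Call a bond damped if $\operatorname{Im}v\ge c\eta$ at both ends. Let $u=Gh$ with $h$ supported in $Z$. Let $\mathcal F(n)$ be the part of $\|u\|_\Gamma^2$ coming from sites that cannot be reached from $Z$ using at most $n$ damped bonds. Then $\mathcal F(n)\lesssim e^{-c\eta n}\mathcal F(0)$.*

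**Proof.** Multiply the equation for $u$ by $\bar u$, sum over those sites and take imaginary parts. This expresses $\mathcal F(n)$ as a sum of $\operatorname{Im}\bar u_xu_y$ over the boundary bonds, which are all damped. Hence $\mathcal F(n)\lesssim\eta^{-1}(\mathcal F(n-1)-\mathcal F(n+1))$ for $n\ge1$. Iterate. ∎

Suppose every path from $x$ to the boundary of a cube contains $\eta^{-2}$ damped bonds. By the lemma and the geometric resolvent identity, up to $O(e^{-c/\eta})$ the column $Ge_x$ is supported in that cube and depends only on the system inside it. We call this *locality*.

**Lemma 4.** *Let $dX=\sum_zX_z\,dB_z$, $X(0)=0$, be a martingale with values in matrices of size at most $\eta^{-C}$, driven by independent Brownian motions. If $\|\sum X_zX_z^*\|$ and $\|\sum X_z^*X_z\|$ are at most $\nu$ up to a stopping time $\le1$, then w.o.p. $\|X\|\le\ell^2\sqrt\nu$ up to that time.*

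**Proof.** By dilation we may take $X$ Hermitian. The second derivative of $\operatorname{tr}e^{aX}$ in the direction $Y$ is at most $a^2\operatorname{tr}(e^{aX}Y^2)$. So $e^{-a^2\nu t/2}\operatorname{tr}e^{aX}$ is a supermartingale until the stopping time. Take $a=\pm\ell^2/\sqrt\nu$. ∎

## 4 Finite volume estimates

### 4.1 Lowering the damping

Let $\eta^{10^{-6}}\le\delta\le\ell^{-C}$ with $C$ sufficiently large. Consider a tuned system with $\eta_x\equiv\eta$ such that, for $x,y\in A$:

- **(a)** $|G_{xy}|\lesssim1$, $|G_{xx}-m|\le\frac14\operatorname{Im}m$, and $|G_{xy}|\prec\delta^3$ if $|x-y|>\eta^{-1/(d+2)}$.
- **(b)** $I\le\bar I$, where $\eta^{1/5}\le\bar I\prec\delta^{20}$.
- **(c)** $\|M\|\prec\delta$.
- **(d)** $\Theta\le(1+O_\prec(\delta))w^{-1}+C\mathcal G$.

Fix boundary values $\varphi$ on the sinks, with $|\varphi|\le1$. On $\mathbb R^A\oplus\mathbb R$ define $\hat{\mathcal E}(f,s)=\mathcal E(f\oplus s\varphi)+s^2/\eta$, with inverse $\hat\Theta$. Assume also

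- **(e)** $\hat{\mathcal E}(f,s)\gtrsim\inf_u\{\sum_A\eta_x(f_x-u_x)^2+\|\nabla u\|^2\}$, the infimum being over finitely supported $u$.

For $\varphi=0$ this follows from (d).

A *step* chooses a subset of $A$. At each of its sites it adds an independent $N(0,\eta_x/2)$ variable to $U_x$ and halves $\eta_x$. The step is *full* if the subset is $A$.

**Theorem 3.** *Perform at most $2\ell^2$ prescribed steps, $n$ of them full. W.o.p. the final system can be tuned so that, for $x,y\in A$,*
$$|G'_{xy}-G_{xy}|\prec\bar I^{1/2},\qquad I'\le2^{1-n/5}\bar I,\qquad\|M'\|\le2^{-n}\|M\|+O_\prec(\delta^2),$$
$$\hat{\mathcal E}'=(1+O_\prec(\delta^3))\,\hat{\mathcal E}^{[\zeta]},\qquad\zeta_x=a_x^{-2}(1/\eta_x'-1/\eta).\tag{4.1}$$
*If $K\le R$ with $R\ge1$, then also $K'\prec R$ and $k'_x\le k_x+O_\prec((\bar IR)^{1/4})$.*

**Proof.** In a given step let $r_x$ be the initial value of $\eta_x$ on the chosen subset, and $0$ elsewhere. For $0\le t\le\frac12$ run
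$$d\eta_x=-r_x\,dt,\qquad dU_x=\sqrt{r_x}\,dB_x,\qquad dv_x=-r_xG_{xx}\,dt,$$
and then retune by Lemma 2. The drift of $v$ cancels the Itô term, so
$$dG_{xy}=-\sum_z\sqrt{r_z}\,G_{xz}G_{zy}\,dB_z.\tag{4.2}$$
Let $\bar I_0=\bar I$. Put $\bar I_{j+1}=2^{-1/5}\bar I_j$ after a full step, and $\bar I_{j+1}=(1+\delta^{1/4})\bar I_j$ otherwise. Thus $\bar I_j\ge\bar\eta^{1/5}$ during step $j$. Within a step, $I$ and $M$ are computed with the weights at its beginning.

Stop the whole process when one of the following fails:
$$|G_{xy}-G_{xy}(0)|\le\delta^9,\qquad I\le2\bar I_j,\qquad\|M\|\le\|M(0)\|+\delta,$$
$$(1-\delta)(\hat\Theta(0)+\zeta)\le\hat\Theta\le(1+\delta)(\hat\Theta(0)+\zeta).$$
Here $\zeta$ is formed with the current $\eta_x$. Until the stop, $\Gamma_x=\eta_xa_x(0)(1+O(\delta^9))$, and (d), (e) hold with the current weights. We show that w.o.p. each bound holds with room to spare. Sums over the steps cost only a factor $\ell^2$.

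**Entries.** The variance rate in (4.2) is at most $I$. So $G_{xy}$ moves by $O_\prec(\bar I_j^{1/2})$ in step $j$, and the retuning has size $\theta\prec\bar I_j^{1/2}$. By Lemma 1 its effect is within all the errors claimed below.

**Fourth powers.** Put $h_y=\eta_yT_{xy}$ and $J_x=\langle h,Th\rangle$. By (4.2) and Cauchy–Schwarz, $I_x$ has drift $O(J_x)$ and variance rate $O(I_xJ_x)$. The inequality $(1-t)^{-1}\ge1+t$ for $t<1$ gives $w^{-1}cw^{-1}\le\Theta-w^{-1}$. Since $T=aw^{-1}cw^{-1}a$, (d) and (3.2) yield
$$J_x\prec\delta I_x+\bar\eta^{1/4}\lesssim\delta\bar I_j.$$
So the step and the retuning increase $I$ by at most $\delta^{1/4}\bar I_j$. After a full step the new weights halve it. Hence $I\le\bar I_{j+1}$ at the start of the next step.

**The matrix $M$.** Its drift has norm at most $\|M\|^2\prec\delta^2$. The coefficient of $dB_z$ is symmetric, and it maps $f$ to the vector
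$$-2\sqrt{r_z\eta_x}\,G_{xz}P_{xz},\qquad P=G\operatorname{diag}(\sqrt{\eta_y}f_y)G.$$
Put $\gamma_z=\sum_y|f_y|^2T_{yz}$. Cauchy–Schwarz gives $|P_{xz}|^2\lesssim\gamma_z$, and $\|\mathbb G\|\le1$ gives $\sum_x\eta_x|P_{xz}|^2\lesssim\gamma_z$. Hence
$$\sum_{x,z}r_z\eta_xT_{xz}|P_{xz}|^2\lesssim I^{1/2}\sum_zr_z\gamma_z\lesssim I^{1/2}\|f\|^2.$$
By Lemma 4 the martingale part is $O_\prec(\delta^5)$. The new weights do not increase $\|M\|$, and they halve it after a full step.

**The Dirichlet form.** By (4.2), $a_i$ is a martingale and $T$ has drift $TrT$. Also $d\Gamma_x=-r_xa_x\,dt$. So the matrix $\Gamma a-\Gamma T\Gamma$ of $\mathcal E$ has drift $-(a-\Gamma T)r(a-T\Gamma)$. Since $r$ lives on the probes,
$$d\hat{\mathcal E}=-\hat{\mathcal E}\,r\Gamma^{-2}\,\hat{\mathcal E}\,dt+\sum_z\sqrt{r_z}\,X_z\,dB_z,\qquad X_z(f,h)=-\operatorname{Im}\big[(f\psi_z)^T\bar S(h\psi_z)\big].$$
Consequently
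$$d\hat\Theta=r\Gamma^{-2}dt-\sum_z\sqrt{r_z}\,\hat\Theta X_z\hat\Theta\,dB_z+\sum_zr_z\hat\Theta X_z\hat\Theta X_z\hat\Theta\,dt.\tag{4.3}$$
The first term is $(1+O(\delta^9))\,d\zeta$. We claim that
$$\sum_zr_zX_z\hat\Theta X_z\prec\delta^6\hat{\mathcal E}.\tag{4.4}$$

Let $f$ be a function on the leads that is a multiple of $\varphi$ on the sinks. By (3.1), $X_z$ vanishes on constants, so we may replace $f$ by $f-f_z$. Now put
$$\gamma_z=\|(f-f_z)\psi_z\|^2,\qquad b=\bar S(f-f_z)\psi_z.$$
Then $\sum_zr_z\gamma_z\lesssim\mathcal E(f)$. The functional $X_z(f,\cdot)$ has coefficients $-\operatorname{Im}b_i\psi_z(i)$, of $\ell^1$ norm $O(\gamma_z^{1/2})$. By (e), the term $s^2/\eta$ and (3.2),
$$\langle X_zf,\hat\Theta X_zf\rangle\lesssim\sum_{y\in A}|b_y|^2T_{zy}+\eta^{1/4}\gamma_z.$$
Write $b=(f-f_z)\psi_z+b'$. By (3.1), $|b_y'|^2\lesssim\eta_y\gamma_z$ and $\|b'\|^2\lesssim\gamma_z$. So $b'$ contributes $O(I^{1/2}\gamma_z)$. After summation over $z$, the other part contributes at most a constant times
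$$\sum_{y,z\in A}\eta_y\eta_zT_{yz}^2(f_y-f_z)^2.$$
Pairs at distance greater than $\eta^{-1/(d+2)}$ give $O_\prec(\delta^6)\mathcal E(f)$, by (a). For the remaining pairs write $f=(f-u)+u$. Using $\eta_yT_{yz}^2\le I$ for the second summand, they give at most
$$CI\Big(\sum_y\eta_y(f_y-u_y)^2+\|\nabla u\|^2\Big).$$
With (e) this proves (4.4).

Conjugate (4.3) by $(\hat\Theta(0)+\zeta)^{-1/2}$, taken at the beginning of the step. The matrix $\hat\Theta(0)+\zeta$ changes by a bounded factor during the step, because $\hat\Theta(0)\ge(2w(0))^{-1}\oplus0$. By (4.4) and Lemma 4, the last two terms of (4.3) contribute $O_\prec(\delta^3)(\hat\Theta(0)+\zeta)$. Since $\zeta$ increases, summing over the steps gives (4.1).

**Flux into the $\varepsilon$-sinks.** The drift of $K$ is
$$\sum_zr_zk_z\Big(\sum_{x\in A}\Gamma_xT_{xz}-a_z\Big)\le0.$$
The coefficient of $dB_z$ is $-2\sqrt{r_z}\operatorname{Re}\psi_z^T1_A\bar{\mathbb G}1_\varepsilon\psi_z$, where $1_\varepsilon$ projects on the $\varepsilon$-sinks. So the variance rate is $O(K)$, and stopping at $K=\ell^{10}R$ shows that $K\prec R$. The drift and the variance rate of $k_x$ are both $O(\sum_zr_zT_{xz}k_z)=O((IK)^{1/2})$. This gives the last claim. ∎

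### 4.2 Removing a defect

Changing the potential on a few frozen sites is a perturbation of small rank, but it may create a resonance. We show that it becomes harmless once some nearby sites are closed as well. When comparing systems, we give $\psi_x$ the value $0$ at a lead that is absent.

**Theorem 4.** *Consider a tuned system with $\eta_x\equiv\eta$, $|G_{xy}|\lesssim1$ on $A\times A$ and $I\le\eta^{1/6}$. Suppose every path of diameter at least $\eta^{-3}$ contains $\eta^{-2}$ damped bonds. Let $Z$ be a set of at most $R$ frozen sites, $1\le R\le\eta^{-10^{-4}}$, and fix arbitrary real values for the potential on $Z$.*

*One can reveal the hidden potential on a random set $Y\subset A$, leaving its conditional law on $A\setminus Y$ unchanged, so that w.o.p. the following holds.*

- *$Y$ lies within distance $\eta^{-4}$ of $Z$.*
- *Closing $Y$ keeps $G$ bounded on $A\times A$.*
- *If $Z$ is closed as well, with the given values, the resulting system satisfies, for $x,y\in A\setminus Y$,*
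$$|G^\sharp_{xy}-G_{xy}|+\|\psi^\sharp_x-\psi_x\|^2\le\eta^{1/5000},\qquad\sum_{x\in A\setminus Y}\eta\|\psi_x^\sharp-\psi_x\|^2\le\eta^{-1/100}.\tag{4.5}$$

**Proof.** We proceed in at most $\ell^2$ rounds, keeping $Z$ frozen until the last one. In a given round $G$ denotes the current system, and $Y$ the set closed in that round. We maintain $|G_{xy}|\lesssim1$ and $I_x\lesssim\eta^{1/6}$ for all $x,y$ in the original set $A$. Put $\theta=\eta^{1/1000}$ and $\nu=\eta^{1/14}$.

**Choice of $Y$.** Let $\mathcal U$ be the span of the $Ge_z$, $z\in Z$. Give it the norm $\|\cdot\|_*$ obtained from $\|\cdot\|_\Gamma$ by omitting the frozen sinks on $Z$. Put $q_x=\sup_{u\in\mathcal U}|u_x|^2/\|u\|_*^2$. Then $\sum_{x\text{ open}}\eta q_x\lesssim R$. Let $Y$ consist of the open $x$ with
$$q_x+\sum_{z\text{ open}}\eta T_{xz}q_z>\theta.$$
Then $\eta|Y|\le W:=CR/\theta$. By Lemma 3 and induction, in round $j$ the set $Y$ lies within $3j\eta^{-3}$ of $Z$. Write $N(u)=\eta\sum_Y|u_z|^2$. Then $N(Ge_x)\lesssim(WI)^{1/2}\ll\nu$, and $\sum_{x\text{ open}}\eta N(Ge_x)\lesssim W$.

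**Closing $Y$.** Add the hidden potential on $Y$, followed by any diagonal perturbation of size $O(\eta)$ on $Y$. Let $u=Gh$ become $u'$, with $h$ fixed. We claim that w.o.p., for $x\in A$,
$$|u'_x-u_x|^2\prec\eta\sum_{z\in Y}T_{xz}|u_z|^2+\nu N(u),\qquad N(u'-u)\prec W\nu N(u),\qquad\|u'-u\|_\Gamma^2\prec N(u).\tag{4.6}$$
To see this, add the potential as a Brownian motion over time $\eta$, keeping $v$ fixed. Then
$$du=\sum_{z\in Y}Ge_z\,u_z\,(-dB_z+G_{zz}\,dt).$$
Stop if an entry of $G$ on $A\times A$ moves by $\eta^{1/20}$, or if $N$ quadruples for $u$ or for one of the columns $Ge_x$. Until then $N(Ge_x)\le\nu$.

The total drift of $u_x$ is $O((\nu N(u))^{1/2})$, and its quadratic variation is $O(N(u))$. So $|u_x(t)-u_x|^2\prec N(u)$. Inserting this improves the bound on the quadratic variation to the first right side in (4.6), which gives the first estimate. The second follows by summing over $Y$. The third follows from (3.1) and Lemma 4.

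For $u=Ge_y$ the first estimate says that entries move by $O_\prec(\nu)$. With the second, this shows that there is no stop. Finally, $\eta^2\|G_{YY}\|_{HS}^2\le W\nu\ll1$. So the perturbation of size $O(\eta)$ is summed by a Neumann series, and it obeys the same bounds. This proves (4.6).

In particular closing $Y$ changes $I_x^{1/4}$ by $O_\prec(\nu^{3/4})\ll\eta^{1/24}$. Our standing bounds therefore survive all rounds.

**An auxiliary damping.** Write the hidden potential on $Y$ as $\xi'-\eta\tau1_Y$, where $\tau\sim N(0,1/W)$ is independent of $\xi'$. This is possible since $\eta|Y|\le W$. Suppose $|\tau|\le1$. Let $G'$ be the system with $Y$ closed and then $\tau$ replaced by $i$. It has leads of strength $\eta$ on $Y$, and (4.6) applies to it.

Take a basis of $\mathcal U$ that is orthonormal for $\|\cdot\|_*$ and orthogonal for $N$. By (4.6), every $u\in\mathcal U$ satisfies $N(u'-u)\le N(u)/4$ and $\|u'-u\|_*^2\prec RN(u)$. Thus $N(u)\lesssim\|u'\|_*^2$, and then $\|u\|_*^2\prec R\|u'\|_*^2$. The first bound in (4.6) now gives
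$$q'_x\prec R(\theta+R\nu)\lesssim R\theta\qquad\text{for open }x\notin Y.$$

**Closing $Z$.** Let $G^\sharp(i)$ be $G'$ with $Z$ closed. The difference $G^\sharp(i)-G'$ is symmetric and has range in $\mathcal U'$. So it equals $\sum C_{jl}u^j(u^l)^T$ in an orthonormal basis of $\mathcal U'$. We have $\|C\|\le2$, because both matrices $\mathbb G$ are contractions. Hence entries change by at most $2(q'_xq'_y)^{1/2}$, and $\psi_x$ changes by $O(q_x'^{\,1/2})$. The latter bound includes the sinks removed from $Z$, because $G'\Gamma_Z^{1/2}$ maps unit vectors into the unit ball of $\mathcal U'$.

**Removing the auxiliary damping.** By Schur's formula, $X(\tau):=\eta G^\sharp(\tau)_{YY}=(\Sigma-\tau)^{-1}$, where $\Sigma$ does not depend on $\tau$ and $\operatorname{Im}\Sigma\le0$. Call the round *successful* if
$$|\tau|\le1,\qquad\|X(i)X(\tau)X(i)\|\le C\sqrt W\,\|X(i)\|_{HS}^2.$$
By (2.5) this has conditional probability at least $\frac12$. So w.o.p. some round succeeds, and we stop at the first.

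The contraction $X(i)$ differs from $\eta G'_{YY}$ by rank at most $R$, so $\|X(i)\|_{HS}^2\lesssim R$. Since
$$X(\tau)=X(i)+(\tau-i)X(i)^2+(\tau-i)^2X(i)X(\tau)X(i),$$
success gives $\|X(\tau)\|\lesssim R\sqrt W$.

Put $n_x=N(G^\sharp(i)e_x)\lesssim N(Ge_x)+q'_x$. By the resolvent identity and (3.1), passing from $i$ to $\tau$ changes entries by $O(R\sqrt{Wn_xn_y})$. It changes $\psi_x$ by a vector of squared norm $O(R\sqrt Wn_x)$. For open $x\notin Y$,
$$R\sqrt Wn_x\prec R^{5/2}\theta^{1/2}\le\eta^{1/4000},\qquad\sum_x\eta R\sqrt Wn_x\lesssim RW^{3/2}.$$
Adding the changes from all rounds gives (4.5). ∎

Suppose in addition that $\Theta\lesssim w^{-1}+\mathcal G$. Then, on $A\setminus Y$,
$$I^\sharp\lesssim\eta^{3/5000},\qquad\|M^\sharp-M\|\lesssim\eta^{10^{-4}},\qquad\mathcal E^\sharp=(1+O(\eta^{10^{-4}}))\,\mathcal E^{[\infty1_Y]}.\tag{4.7}$$
The first two bounds follow as in Lemma 1. For the third, let $f$ be supported in $A\setminus Y$. Both $\|[f,\mathbb G^\sharp-\mathbb G]\|_{HS}^2$ and the energy of the edges from $A\setminus Y$ to $Y$ are $O(\sum_x\eta\|\psi_x^\sharp-\psi_x\|^2f_x^2)$. Now apply (3.3).

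## 5 Infinite volume limit

### 5.1 Scales and good sites

Let $\alpha=10^6d$ and $\beta=30d\alpha$. Put $\eta_0=\lambda^2$, and choose $\eta_{k+1}\in(\frac12\eta_k^\alpha,\eta_k^\alpha]$ with $\eta_k/\eta_{k+1}$ a power of $2$. With $0<b\le10^{-6}$ from Appendix A, set
$$\ell_k=\log(1/\eta_k),\qquad L_k=\lceil\eta_k^{-10}\rceil,\qquad\varepsilon_k=\eta_k^{1000\beta},\qquad\delta_0=\lambda^b,\qquad\delta_{k+1}=\delta_k^{3/2}.$$
For small $\lambda$, all pairs $(\eta_k,\delta_k)$ and $(\eta_{k+1},\delta_k)$ are admissible in Sec. 4.1. We drop the index $k$ when possible and mark level $k+1$ by a prime.

Write $\lambda V_x=B_x(\lambda^2)$ with independent Brownian motions. At level $k$ there is a set $A_k$ of open sites, starting from $A_0=A_1=\mathbb Z^d$. On $A_k$ we put $\eta_x=\eta_k$ and $U_x=B_x(\lambda^2-\eta_k)$. All other sites are closed.

For $k\ge1$ and $\varepsilon\in[\varepsilon_k,\varepsilon_{k-1}]$, define $g^{k,\varepsilon}$ by starting from $g\equiv m$ and repeating the following $\lceil\ell^3\rceil$ times. Replace every $g_x$ by $G_{xx}$ computed in $Q(x,2L)$, or by $m$ if that value is outside $\mathcal D$.

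For the resulting system in a cube, let $\mathcal E^0$ be the part of $\mathcal E$ coming from pairs of probes in $A_k$. Given a number $\sigma_k$, put
$$\mathcal R(f)=\min_u\Big\{\sum_{A_k}w_y(f_y-u_y)^2+\sigma_k\|\nabla u\|^2\Big\},$$
with $u$ vanishing outside the cube. Here we take $w_y=\eta(\operatorname{Im}g_y)^2$, which is the previous $w_y$ when the system is tuned.

**Definitions.** A site $x$ is *regular* at $(k,\varepsilon)$ if the system in $Q(x,100L)$ has the following properties, with $y,z$ ranging over $A_k\cap Q(x,50L)$.

- **(R1)** Every path in $Q(x,100L)$ of diameter at least $L$ contains $L^{1/2}$ bonds with both ends in $A_k$.
- **(R2)** $|G_{yy}-g_y|\le e^{-\ell^2}$, $|G_{yz}-G^0_{yz}|\le\sum_{j<k}\delta_j$, $I_y\le\delta^{20}$ and $\|(M_{yz})\|\le\delta$. Also $|G_{yz}|\le\delta^3$ if $|y-z|>\eta^{-1/(d+2)}$.
- **(R3)** $|\mathcal E^0(f)-\mathcal R(f)|\le\delta\mathcal R(f)$ for $f$ supported in $A_k\cap Q(x,50L)$.
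- **(R4)** $k_y\le\delta$ and $\sum_y\eta k_y\le\eta^{-1/8}$.

The site is *good* if it is regular at $(k,\varepsilon_k)$ and that system has $\|G\|\le\varepsilon_k^{-1/4}$. Otherwise it is *bad*. We obtain $A_{k+1}$ from $A_k$ by deleting all sites within distance $\eta_{k+1}^{-4}$ of a bad site.

The construction respects all lattice symmetries. The level $k$ objects at $x$ depend only on the Brownian motions in $Q(x,\ell^4L)$. The set $A_{k+1}$ is determined by what has been revealed at level $k$. Hence, given that information, the hidden increments on $A_k$ are independent Brownian motions.

**Theorem 5.** *For small $\lambda$ there are numbers $\sigma_1\asymp\lambda^{-2}$ and $\sigma_{k+1}=(1+O(\delta_k))\sigma_k$ such that, for all $k\ge1$ and $\varepsilon\in[\varepsilon_k,\varepsilon_{k-1}]$,*
$$\mathbb P(0\text{ is not regular at }(k,\varepsilon))\le e^{-c\ell_k^2},\qquad\mathbb P(0\text{ is bad at level }k)\le\eta_k^\beta.$$

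We need two lemmas.

**Lemma 5.** *The system in $Q(0,100L)$ satisfies $\mathbb P(\|G\|\ge1/t)\lesssim\lambda^{-1}L^dt^{1/4}$ for $t\le1$.*

**Proof.** Suppose $\|G^{-1}u\|\le t$ with $\|u\|=1$. The imaginary part of $\langle u,G^{-1}u\rangle$ gives $\varepsilon\le t$ and $\|1_{A_k}u\|^2\lesssim t/\eta$. Except with probability $CL^dt^{1/4}$, the hidden potential is at most $\eta^{1/2}t^{-1/4}$ throughout the cube. Then $\|(H_Q-E)u\|\lesssim t^{1/4}$, and Wegner's estimate applies. ∎

Minimizing over $u$ gives $\mathcal R$ the conductances $w_y(w-\sigma_k\Delta)^{-1}_{yz}w_z$. They describe a simple random walk killed with probability at least $c\eta^2$ at each visit to $A_k$. So under (R1) they are local, like the $c_{yz}$. Up to exponentially small errors,
$$\mathsf D(f):=\mathcal E^0(f)-\mathcal R(f)=\tfrac12\sum_{y,z\in A_k}d_{yz}(f_y-f_z)^2,\tag{5.1}$$
where $\sum_z|d_{yz}|\lesssim1$ and $d_{yz}=0$ for $z\notin Q(y,2L)$. Such errors are absorbed by the Poincaré inequality $\|f\|^2\lesssim(\eta^{-1}+|\Lambda|)\mathcal R(f)$.

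**Lemma 6.** *Let $|\Lambda|\le\eta^{-C}$. If $f$ is supported on regular sites of $A_k$ at distance greater than $100L$ from $\partial\Lambda$, then $|\mathsf D(f)|\lesssim\delta\mathcal R(f)$.*

**Proof.** Take a partition of unity $\chi_i$ supported in $Q(x_i,L)$, $x_i\in L\mathbb Z^d$. Take cutoffs $\tilde\chi_i$ equal to $1$ on $Q(x_i,3L)$ and supported in $Q(x_i,4L)$. All gradients are $O(1/L)$.

Let $u$ be the minimizer for $\mathcal R(f)$, $\bar u_i$ its mean on $Q(x_i,4L)$, and $\mathcal R_i$ the part of the minimal energy in $Q(x_i,10L)$. Put
$$h=\sum_i\chi_i\bar u_i,\qquad f_i=\tilde\chi_i(f-\bar u_i),\qquad h_i=\tilde\chi_i(h-\bar u_i).$$
We have $f=\sum_i\chi_if_i+h$. In $\mathsf D(f,h)$ insert $1=\sum_i\frac12(\chi_i(y)+\chi_i(z))$ and use the product rule. This gives
$$\mathsf D(f)=\sum_i\Big\{\mathsf D(f_i,\chi_if_i)+\tfrac12\mathsf D(\chi_if_i,h_i)+\tfrac12\mathsf D(f_i,\chi_ih_i)-\tfrac12\mathsf D(\chi_i,f_ih_i)\Big\}.$$
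Only cells within $3L$ of the support of $f$ contribute, and (R3) applies to each of them.

By the Poincaré inequality, $|h_i|+L|\nabla h_i|\lesssim b_i$, where $\sigma_kL^{d-2}b_i^2=\mathcal R_i$. Use $u-\bar u_i$, multiplied by the same cutoffs, as a test function. This shows that $\mathcal R$ is $O(\mathcal R_i)$ on $f_i$, $\chi_if_i$, $h_i$ and $\chi_ih_i$. Likewise $\mathcal R(f_ih_i)\lesssim b_i^2\mathcal R_i$ and $\mathcal R(\chi_i)\lesssim\sigma_kL^{d-2}$. Each brace is therefore $O(\delta\mathcal R_i)$. ∎

### 5.2 Proof of Theorem 5

By Lemma 5 the first bound of the theorem implies the second. Assume both at a level $k\ge1$, and let $\varepsilon\in[\varepsilon_{k+1},\varepsilon_k]$. The first level is treated at the end.

**Starting system.** Let $\Lambda=Q(0,2L'^2)$. The probability that $\Lambda$ contains $\ell$ bad sites at mutual distances greater than $2\ell^4L$ is at most $(|\Lambda|\eta^\beta)^\ell\le e^{-\ell^2}$. So we may assume that it contains at most $R=L^{2d}$ bad sites.

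Let $A$ be the set of good sites of $A_k$ in $Q(0,L'^2)$. Freeze the other sites of $A_k\cap\Lambda$, and use $g^{k,\varepsilon_k}$ everywhere.

At good sites, replacing $\varepsilon_k$ by $\varepsilon$ changes the columns of $G$ by $O(\varepsilon_k^{1/2})$. Since $\varepsilon_k^{1/2}\le|\Lambda|^{-100}$, errors of this size are negligible here. So is the effect of tuning exactly. Locality, (R2) and Lemma 6 now give (a)–(d) with $\bar I=2\delta^{20}$. Up to negligible errors, $\mathcal E=\mathcal R+\mathsf D$ on $\mathbb R^A$.

A path of diameter $r$ crosses $cr/L$ disjoint slabs of width $3L$. By (R1) it uses a bond of $A_k$ in each slab that is free of bad sites. This gives the path hypothesis of Theorem 4 at scale $\eta'$. Discarding also the $O(R\eta'^{-4})$ slabs that meet deleted sites gives (R1) at level $k+1$, throughout $Q(0,L'^2/4)$.

**Passing to the next level.** We perform three operations, with $\varphi=0$.

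1. Lower $\eta$ to $\eta'$ by full steps. Theorem 3 gives $I\le\eta'^{1/6}$ and $\|M\|\prec\delta^2$. It also gives $|G_{xy}|\prec\delta^{10}$ for $y\notin Q(x,2L)$.
2. Let $Z$ be the set of bad sites of $A_k$ in $Q(0,L'^2/2)$. Reveal their potential, apply Theorem 4, and retune.
3. Consider the open sites within $\eta'^{-4}$ of a bad site in $Q(0,L'^2/2)$. Halve their variances $\lfloor2\ell'^2\rfloor$ times. By (4.1), (4.5) and (4.7), Theorem 3 applies with parameters $(\eta',\delta)$ and $\bar I=\eta'^{1/2000}$. Then close these sites and retune, at a cost $O(e^{-c\ell'^2})$.

We also need the flux into the $\varepsilon$-sinks. Until $Z$ is closed, a column $u=Ge_x$ with $x\in A$ satisfies $u=G^{\rm start}(e_x+Bu)$, where w.o.p. $B$ is a bounded diagonal matrix supported on $A$. Since $u$ is bounded on $A$, we get $k_x\lesssim\varepsilon_k^{1/2}|\Lambda|^2$, which is negligible.

Closing $Z$ changes $\mathbb G$, on the remaining leads, by rank at most $R$ and norm at most $2$. So after operation 2 we have $K\lesssim R$, and $k_x\prec\eta'^{1/5000}$ by (4.5). After operation 3,
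$$K\prec R,\qquad k_x\prec\eta'^{10^{-4}}.\tag{5.2}$$

Let $A'$ be the final open set and $g^*$ its tuning. Combining (4.1) and (4.7) gives
$$\mathcal E'=(1+O_\prec(\delta^3))\,(\mathcal R+\mathsf D)^{[\zeta]},\tag{5.3}$$
with $\zeta=\infty$ on $A\setminus A'$. On $A'$, both $\zeta$ and $\zeta+1/w$ equal $(1+O(\delta^9))/w'$.

**Identifying the final system.** In $Q(0,L'^2/4)$ the final system has the open set and the potential of level $k+1$. Run the iteration that defines $g^{k+1,\varepsilon}$. After $n$ iterations, restrict the result to $Q(0,L'^2/4-3nL')$ and extend it by $g^*$. By locality, the next iterate agrees on the next cube with $\Phi$ of this extension, up to $O(e^{-c/\eta'})$.

Initially $|m-g^*|\lesssim\delta_0$. By Lemma 2 the iterates stay that close to $g^*$, and their $\ell^2$ distance from it is halved each time. So $g^{k+1,\varepsilon}=g^*+O(e^{-c\ell'^3})$ on $Q(0,100L')$. By locality it suffices to check regularity for the final system. We have proved (R1), (R2) and (R4).

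**Homogenization.** It remains to prove (R3). Put $r=\eta'^{-1/4}$. For $u$ supported in $Q(0,60L')$, let $\hat u$ be its convolution with a smooth probability kernel of width $r$. By Fourier transformation,
$$\|u-\hat u\|\lesssim r\|\nabla u\|,\quad\|\nabla\hat u\|\le\|\nabla u\|,\quad\|\nabla^2\hat u\|\lesssim\|\nabla u\|/r,\quad\|\hat u\|_\infty^2\lesssim\|\nabla u\|^2/r.\tag{5.4}$$

For good $y\in A_k$ let $d(y)=\frac12\sum_zd_{yz}(z-y)(z-y)^T$, computed in $Q(y,100L)$ at $\varepsilon_k$. Put $d(y)=0$ at all other sites. This field is stationary, is bounded by $CL^2$, and has dependence range $2\ell^4L$. By symmetry its mean is a scalar $\bar d$.

By Hoeffding's inequality, w.o.p. its averages over all cubes of side $r^{1/2}$ in $\Lambda$ are within $\eta$ of $\bar d$. On this event, for all such $u$,
$$\mathsf D(\hat u1_A)=\bar d\,\|\nabla\hat u\|^2+O(\eta)\|\nabla u\|^2.\tag{5.5}$$
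Indeed, we drop the pairs in (5.1) that contain a bad site, expand $\hat u$ to first order, and replace $d(y)$ by its averages. By (5.4), each of these costs at most $L^{10d}r^{-1/2}\|\nabla u\|^2$. Taking $u$ slowly varying and using Lemma 6 shows that $|\bar d|\lesssim\delta\sigma_k$. We define $\sigma_{k+1}=\sigma_k+\bar d$.

Now let $f$ be supported in $A'\cap Q(0,50L')$. Let $u$ minimize $\sum_{A'}w'(f-u)^2+\sigma_k\|\nabla u\|^2$, with minimum $e$. By (R1) at level $k+1$, $u$ is negligible outside $Q(0,60L')$. For $h$ on $A$ put
$$\mathcal Q(h)=\mathcal R(h)+\sum_x(f_x-h_x)^2/\zeta_x.$$
The series law gives $\min\mathcal Q\ge(1-C\delta^9)e$. By (5.4), $\mathcal Q(\hat u1_A)\le(1+C\delta^9)e$. Since $\hat u$ competes with $u$, (5.4) also gives $\sigma_k\|\nabla\hat u\|^2=\sigma_k\|\nabla u\|^2+O(\delta^9)e$.

Let $h_*$ minimize $\mathcal Q$. Since $|\mathsf D|\lesssim\delta\mathcal R$, completing the square yields
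$$\min(\mathcal Q+\mathsf D)=\mathcal Q(h_*)+\mathsf D(h_*)+O(\delta^2)e.$$
Moreover $\mathcal R(h_*-\hat u1_A)\le\mathcal Q(\hat u1_A)-\mathcal Q(h_*)\lesssim\delta^9e$. So (5.3) and (5.5) give
$$\mathcal E'(f)=e+\bar d\,\|\nabla u\|^2+O(\delta^2)e.$$
Completing the square in the same way gives the same expression for $\mathcal R'(f)$. By (5.2), (3.3) and locality, the sinks contribute at most $\delta^2e$ to $\mathcal E'(f)$. Since $C\delta^2\le\delta'$, (R3) follows.

**The first level.** For $k=0$ take $U=0$ and $g\equiv m$, with no bad sites. Lemma 8 supplies (a)–(d), and only operation 1 is needed. By (A.1), on $\mathbb Z^d$ the inverse of $\mathcal E^{[\zeta]}$ has symbol $\zeta+1/(\sigma_1\omega(p))+O(\lambda^{-20})$, and $\lambda^{-20}\le\delta_0^2\zeta$. The minimizers defining $\mathcal E^{[\zeta]}$ and $\mathcal R'$ decay exponentially on a scale at most $\eta_1^{-1}$, so the boundaries have negligible effect. This gives (R3). The other properties follow as above. ∎

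## 6 Diffusion

From now on $\lambda$ is fixed, and $o(1)$ refers to $\varepsilon\downarrow0$, uniformly in $E\in\mathcal I$. Put $\sigma(E)=\lim\sigma_k$.

### 6.1 Proof of Theorem 1

Choose $k$ with $\varepsilon\in[\varepsilon_k,\varepsilon_{k-1}]$. Then $L=L_k\le\varepsilon^{-1/(2000d)}$. Let $\Lambda=Q(0,2\varepsilon^{-30})$. Keep the sites of $A_k\cap Q(0,\varepsilon^{-30})$ open and freeze the rest of $A_k$. W.o.p. every site of $\Lambda$ is regular at $(k,\varepsilon)$. All energies below are bounded by powers of $1/\varepsilon$, so exceptional events do not affect their expectations.

Let $\varepsilon^3\le|p|\le L^{-2}$. Fix a nonzero $\chi\in C_c^\infty(\mathbb R^d)$ with $|\chi|\le1$, and give the sinks the values
$$\varphi(x)=\chi(\varepsilon^{20}x)\cos(p\cdot x).$$
By Lemma 6 and $\mathcal E\ge\mathcal E^0$, conditions (a)–(e) hold after a negligible retuning. Apply Theorem 3 with $\lfloor2\ell^2\rfloor$ full steps.

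The remaining variances are smaller than any power of $\varepsilon$. So by Combes–Thomas the final system agrees with $(H-E-i\varepsilon)^{-1}$ near the support of $\varphi$, up to errors of that size. In particular, for the true Green's function,
$$\operatorname{Im}G_{yy}\ge c\quad\text{for all }y\in A_k\cap Q(0,1/\varepsilon),\quad\text{w.o.p.}\tag{6.1}$$
Since $\mathbb P(0\notin A_k)\lesssim\sum_j\eta_{j+1}^{-4d}\eta_j^\beta$ is small, this gives $\rho_\varepsilon\ge c$. The upper bound is Wegner's.

**A conserved energy.** Series resistances at the probes do not change $\min_f\mathcal E(f\oplus\varphi)$. By (4.1) this minimum is conserved, up to a factor $1+o(1)$ and an additive error $O(1/\eta)$. Its final value is $\frac12\varepsilon^2\sum_{x,y}|G_{xy}|^2(\varphi_x-\varphi_y)^2$. The expectation of this is $\|\varphi\|^2(\Xi(p)+O(\varepsilon^{10}))$, where
$$\Xi(p)=\varepsilon^2\sum_x(1-\cos p\cdot x)\bar T(x)\le2\pi\varepsilon\rho_\varepsilon.\tag{6.2}$$

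**Its initial value.** For regular $y\in A_k$ let $\kappa_y=\Gamma_yk_y$, computed in $Q(y,100L)$. Put $\kappa_y=0$ otherwise, and let $\mu=\mathbb E\kappa_0$. Since $\kappa_0\lesssim\min(1,\varepsilon\|G\|^2)$, Lemma 5 with $t=\varepsilon^{1/4}$ gives $\mu\le L^{-3}$.

Let $\mathcal E^s$ be the energy of the edges between sinks. All edges have length $O(L)$, so Lemma 6 gives
$$\mathcal E(f\oplus\varphi)=(1+O(\delta))\Big\{\mathcal R(f)+\sum_y\kappa_y(f_y-\varphi_y)^2\Big\}+\mathcal E^s(\varphi)+O\Big(\frac{p^2L^2}\delta\sum_{|y|\le C\varepsilon^{-20}}\kappa_y\Big).$$
The last term has expectation $o(\min(\mu,p^2))\|\varphi\|^2$.

Put $s=\sigma_kp^2/(\mu+\sigma_kp^2)$. We claim that the minimum of the brace has expectation $(1+o(1))s\mu\|\varphi\|^2$. The choice $f=u=(1-s)\varphi$ gives the upper bound.

For the lower bound put $h=s\kappa\varphi$. Completing squares shows that the brace is at least
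$$(2s-s^2)\sum_y\kappa_y\varphi_y^2-\langle h,(w^{-1}+\mathcal G/\sigma_k)h\rangle.$$
By (R4), $\kappa_y/w_y\lesssim\delta$. Splitting at distance $\eta^{-1/4}$, (R4) also gives
$$\sum_{z\in Q(y,2\ell^4L)}\kappa_z\mathcal G_{yz}\prec\eta^{1/2}+\eta^{1/8}.$$
More distant $\kappa_z$ are independent of $\kappa_y$. Also $\langle\varphi,\mathcal G\varphi\rangle=(1+o(1))\|\varphi\|^2/p^2$. So the expected lower bound is
$$\Big[(2s-s^2)\mu-\frac{s^2\mu^2}{\sigma_kp^2}-o(s\mu)\Big]\|\varphi\|^2=(1-o(1))s\mu\|\varphi\|^2.$$
This proves the claim.

By stationarity, $\mathbb E\,\mathcal E^s(\varphi)=\|\varphi\|^2(\Xi^s(p)+O(\varepsilon^{10}))$. Here $\Xi^s(p)=\sum_{x\in Q(0,2L)}\gamma_x(1-\cos p\cdot x)$, with nonnegative coefficients that have the symmetries of the lattice. We have shown that
$$\Xi(p)=(1+o(1))\Big[\frac{\mu\sigma p^2}{\mu+\sigma p^2}+\Xi^s(p)\Big]+O(\varepsilon^{10}),\qquad\varepsilon^3\le|p|\le L^{-2}.\tag{6.3}$$
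Comparing with (6.2) at $|p|=L^{-2}$ gives $\mu\lesssim\varepsilon$ and $\Xi^s(p)\lesssim\varepsilon L^4p^2$. To identify $\mu$ we must show that no mass stays near the origin.

**Lemma 7.** $\varepsilon\sum_{|x|\le L^4}\bar T(x)=o(1)$.

**Proof.** We first show that $\mathbb P(\operatorname{Im}G_{00}\le\varepsilon^{1/4})=o(1)$.

Fix a large $j$. Outside an event whose probability tends to zero as $j\to\infty$, three things hold: $0$ is good at level $j$, no site of $Q(0,2L_j)$ is deleted at a later level, and $|V|\le L_j$ on that cube.

Let $\Omega$ be the set of sites reached from $0$ without using a bond with both ends in $A_j$. By (R1), $\Omega\subset Q(0,L_j)$. By (6.1), w.o.p. $\operatorname{Im}G_{yy}\ge c$ at both ends $y$ of each bond leaving $\Omega$. Let $\gamma$ be the maximum of $|G_{0y}|$ over these ends.

The function $u=1_\Omega Ge_0$ has finite support and solves $(H-E-i\varepsilon)u=e_0+O(\gamma)$. Solving this equation hyperplane by hyperplane from the right gives $|u|\le C_j\gamma$ on $x_1\ge0$. Solving from the left gives the same on $x_1\le0$. The equation at $0$ then forces $\gamma\ge c_j$.

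So it suffices to bound, for each fixed $y\ne0$, the probability of
$$\operatorname{Im}G_{00}\le\varepsilon^{1/4},\qquad|G_{0y}|\ge c_j,\qquad\operatorname{Im}G_{yy}\ge c.$$
Suppose two values $V_y,V_y'$ satisfy these conditions, the rest of the potential being fixed. We have $Ge_0-G'e_0=\lambda(V'_y-V_y)G'_{y0}Ge_y$ and $\varepsilon\|Ge_x\|^2=\operatorname{Im}G_{xx}$. Hence $|V_y-V'_y|\le C_j\varepsilon^{1/8}$, and the probability is at most $C_j\varepsilon^{1/8}$. Letting $\varepsilon\to0$ and then $j\to\infty$ proves the first claim.

Now put $\Pi=\varepsilon\sum_{|x|\le L^4}|G_{0x}|^2/\operatorname{Im}G_{00}\in[0,1]$. By the fractional moment bound, all these $|G_{0x}|$ are at most $\varepsilon^{-1/4}$ with probability $1-o(1)$. Hence $\mathbb E\Pi=o(1)$.

Changing $V_0$ multiplies $Ge_0$ by a scalar, so $\Pi$ does not depend on $V_0$. Averaging first over $V_0$ gives $\mathbb E[\Pi\operatorname{Im}G_{00}]\lesssim\mathbb E\Pi$. ∎

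For $L^{-3}\le|p|\le2L^{-3}$, (6.3) gives $\Xi(p)=\mu+o(\varepsilon)$. Average (6.2) over this shell with a smooth density. The average of $\cos p\cdot x$ is $o(1)$ for $|x|>L^4$. So by Lemma 7 the average of $\Xi$ is $\pi\varepsilon\rho_\varepsilon+o(\varepsilon)$. Therefore
$$\mu=(1+o(1))\pi\varepsilon\rho_\varepsilon.$$

Take $p=(\varepsilon^3,0,\dots,0)$ in (6.3). This gives $\Xi(p)=(1+o(1))\sigma p^2$. Commuting $x_1$ twice with $G$ gives $\sum x_1^4\bar T(x)\lesssim\varepsilon^{-6}$. Expanding the cosine therefore yields (2.1). The convergence is uniform, so $\sigma$ is continuous.

Finally, $\sum_xe^{ip\cdot x}\bar T(x)=\pi\rho_\varepsilon/\varepsilon-\Xi(p)/\varepsilon^2$. So (6.3) gives (2.2) for $|p|\ge\varepsilon^3$, and (2.1) gives it for smaller $p$. ∎

### 6.2 Proof of Theorem 2

The functional $\operatorname{Tr}_0X=\mathbb E\,X_{00}$ is a positive trace on translation covariant random operators. Its positivity lets us pass from resolvents to fixed times.

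**Central limit theorem.** Let $H_p=e^{ip\cdot x}He^{-ip\cdot x}$. The formula $\nu_p(J_1\times J_2)=\operatorname{Tr}_0[1_{J_1}(H)1_{J_2}(H_p)]$ defines a positive measure with first marginal $\rho\,dE$. For bounded $a$,
$$\sum_xe^{ip\cdot x}\,\mathbb E|a(H)_{x0}|^2=\int\overline{a(E_1)}\,a(E_2)\,d\nu_p.\tag{6.4}$$
By residues and Cauchy–Schwarz, uniformly in $E_1,E_2$,
$$\frac\varepsilon\pi\int\frac{F(E)^2\,dE}{(E_1-E+i\varepsilon)(E_2-E-i\varepsilon)}=\frac{2\varepsilon F(E_1)^2}{2\varepsilon+i(E_2-E_1)}+o(1).$$
Take $p=q/\sqrt t$ and $\varepsilon=s/t$. Let $\tilde\nu_t$ be the image of $F(E_1)^2d\nu_p$ under $u=t(E_2-E_1)$. By (2.2) and dominated convergence, for every $s>0$,
$$\int\frac{2s}{2s+iu}\,d\tilde\nu_t(u)\longrightarrow\int F^2\rho\,\frac{2s}{2s+2Dq^2}\,dE.$$
The right side is the same transform of the mixture of Cauchy laws of width $2D(E)q^2$, with weight $F^2\rho\,dE$. That mixture has the same mass as $\tilde\nu_t$. So $\tilde\nu_t$ converges to it weakly.

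Now take $a(E)=F(E)e^{-itE}$ in (6.4). By tightness we may replace $F(E_2)$ by $F(E_1)$. The result is $\int e^{-iu}d\tilde\nu_t+o(1)$, which gives (2.3).

**Mean square displacement.** Let $j=i[H,x_1]$, a bounded operator. Define the finite, positive, symmetric measure $\mathcal M(J_1\times J_2)=\operatorname{Tr}_0[1_{J_1}(H)\,j\,1_{J_2}(H)\,j]$. For resolvents, and hence for $a\in C_c^\infty$,
$$\sum_xx_1^2\,\mathbb E|a(H)_{x0}|^2=\int\Big|\frac{a(E_1)-a(E_2)}{E_1-E_2}\Big|^2d\mathcal M.\tag{6.5}$$
Thus (2.1) says that, uniformly on $\mathcal I$,
$$\int\frac{\varepsilon^2\,d\mathcal M}{|E_1-E-i\varepsilon|^2\,|E_2-E-i\varepsilon|^2}\longrightarrow2\sigma(E).\tag{6.6}$$
Integrating over $E\in\mathcal I$ gives
$$\mathcal M\{E_1\in\mathcal I,\ |E_1-E_2|\le r\}\lesssim r\qquad\text{for all }r>0.\tag{6.7}$$

Let $\mathcal M_t$ be the image of $tF(E_1)^2d\mathcal M$ under $u=t|E_1-E_2|$. Integrate (6.6) against $F(E)^2dE$, with $\varepsilon=s/t$. Pairs with both energies outside $\mathcal I$ contribute $O(\varepsilon^2)$. Among the other pairs, those with $u>r$ contribute $O(s/r)$, by (6.7). For bounded $u$ we may replace $F(E)$ by $F(E_1)$. Hence
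$$\int\frac{2\pi s}{u^2+4s^2}\,d\mathcal M_t(u)\longrightarrow2\int F^2\sigma\,dE\qquad\text{for every }s>0.$$
By (6.7) and uniqueness of the Stieltjes transform in $u^2$, $\mathcal M_t$ converges vaguely to $4\pi^{-2}\int F^2\sigma$ times Lebesgue measure on $[0,\infty)$.

For $a(E)=F(E)e^{-itE}$,
$$|a(E_1)-a(E_2)|^2=(F(E_1)-F(E_2))^2+4F(E_1)F(E_2)\sin^2(u/2).$$
The first term contributes $O(1)$ to (6.5). For the second, (6.7) again controls large $u$. So (6.5), divided by $t$, tends to
$$\frac4{\pi^2}\int F^2\sigma\,dE\int_0^\infty\frac{4\sin^2(u/2)}{u^2}\,du=\frac4\pi\int F^2\sigma\,dE.$$
Summing over the $d$ coordinates gives (2.4). ∎

## Appendix A. The free Green's function

Near $\mathcal I$ the level surfaces $\Sigma_e=\{\omega=e\}$ are smooth. The free density of states is therefore smooth and positive there, and its Stieltjes transform is smooth up to the real axis. A contraction argument gives $m$, within $O(\lambda^2)$ of the boundary value at $E$.

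Put $\gamma=\lambda^2\operatorname{Im}m$ and $\hat G(k)=(\omega(k)-E-\lambda^2m)^{-1}$. Consider the system with all sites open, $U=0$, $g\equiv m$, $\eta=\lambda^2$ and $\varepsilon=0$. Its form $\mathcal E$ has symbol $w(1-P(p))$ and its matrix $M$ has symbol $\hat M(p)$, where $w=\gamma\operatorname{Im}m$ and, with $dk$ normalized,
$$P(p)=\lambda^2\int\hat G(k)\overline{\hat G(k+p)}\,dk,\qquad\hat M(p)=\lambda^2\int\hat G(k)\hat G(k+p)\,dk.$$

**Lemma 8.** *This system satisfies (a)–(d) with $\delta=\lambda^b$ and $\bar I=\delta^{20}$, for all sufficiently small $b>0$. Moreover, for some $\sigma_1\asymp\lambda^{-2}$,*
$$\frac1{w(1-P(p))}=\frac1{\sigma_1\omega(p)}+O(\lambda^{-20}).\tag{A.1}$$

**Proof.** *Decay.* No open piece of $\Sigma_e$ lies in a hyperplane. Otherwise $\sum\cos k_j$ would be constant on the whole hyperplane, by analyticity. This is impossible for $d\ge3$, since one linear relation cannot cancel all the frequencies.

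The analytic surfaces $\Sigma_e$ are thus of finite type, uniformly by compactness. The Fourier transforms of their smooth measures are $O(|x|^{-c})$ [St, Ch. VIII, §3.2], and the derivatives of these transforms in $e$ are $O(1+|x|)$. Integrating against $(e-E-\lambda^2m)^{-1}$ gives $|G^0_{0x}|\lesssim(1+|x|)^{-c}$, with a smaller $c$. This proves (a). Also $I\lesssim\lambda^2r^d+r^{-2c}$ for every $r\ge1$, which proves (b).

*Large momenta.* The function $(\omega(k+p)-\omega(k))/|p|$ belongs to the compact family
$$h(k)=\sum_j\alpha_j\sin(k_j+\beta_j),\qquad\max_j|\alpha_j|\asymp1.$$
No such $h$ vanishes on an open piece of $\Sigma_e$. If it did, $\nabla h$ would be parallel to $\nabla\omega$ there, so the ratios $\alpha_j\cos(k_j+\beta_j)/\sin k_j$ would agree. At generic points any two coordinates vary independently, so the ratios would equal one constant. Then $h$ would be a nonzero multiple of $\sum\cos k_j=d-e/2$, which is not zero.

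By compactness the order of vanishing of $h$ on $\Sigma_e$ is bounded. The van der Corput sublevel estimate then shows that $\{|h|\le t\}$ has surface measure $O(t^c)$.

Split the integrals for $P$ and $\hat M$ according to whether $\omega(k)$ and $\omega(k+p)$ are both within $\lambda^{3/2}$ of $E$. Cauchy–Schwarz gives
$$|P(p)|+|\hat M(p)|\lesssim\lambda^{1/4}+(\lambda^{3/2}/|p|)^c\lesssim\lambda^{c'}\qquad(|p|\ge\lambda).$$

*Small momenta.* For $|p|<\lambda$ write
$$\hat M(p)=\lambda^2\int_0^1ds\int\big(s\omega(k)+(1-s)\omega(k+p)-E-\lambda^2m\big)^{-2}dk.$$
The interpolated dispersion has no critical value near $E$, so the inner integral is bounded. This proves (c).

Since $P$ is the characteristic function of a symmetric law, $1-P(np)\le n^2(1-P(p))$. Choosing $n$ with $\lambda\le n|p|\le2\lambda$ gives $1-P(p)\gtrsim p^2/\lambda^2$. With the bound for large momenta this proves (d).

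Finally, $w(1-P(p))=\sigma_1p^2+O(\lambda^{-8}p^4)$, where by Plancherel
$$\sigma_1=\tfrac12\gamma^2\int(\partial_1\omega)^2|\hat G|^4\,dk\asymp\lambda^{-2}.$$
Together with $w(1-P(p))\gtrsim\lambda^2p^2$, this gives (A.1). ∎
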